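\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\wn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{col}{Corollary}[section]
\newtheorem{defi}{Definition}[section]

\title[Contact discontinuities without heat conduction]{Stability of contact discontinuities for viscous gases without heat conduction}
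\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the compressible Navier-Stokes equations in $\R^3$ with viscous heating and zero heat conductivity, for a general equation of state. Every state at rest with constant pressure is an equilibrium of this system. We prove that these equilibria are nonlinearly stable as soon as the density has striated regularity. The density may jump by an arbitrary amount across a flat or curved interface, and need not have a limit at infinity. Small perturbations of the velocity and pressure generate a unique global solution, which converges to a nearby equilibrium, and the interface stays regular uniformly in time. For an ideal gas, the density may be any measurable function lying between two positive constants. We also show that tangential regularity of the pressure cannot be dropped: without it, there is norm inflation in $L^\infty$.
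\end{abstract}
\maketitle

\noindent{\small\textbf{2020 Mathematics Subject Classification:} 35Q35 (primary); 76N10, 35B35, 35B40, 35A02 (secondary).}

\section*{Introduction}

A viscous gas that fills $\R^3$ and does not conduct heat is governed by the system
\begin{equation}\label{NS}
\left\{\begin{array}{l}
\pa_t\rho+\dv(\rho u)=0,\\[.5ex]
\pa_t(\rho u)+\dv(\rho u\otimes u)+\na P=\dv\S(\na u),\\[.5ex]
\pa_t(\rho E)+\dv\bigl((\rho E+P)u\bigr)=\dv\bigl(\S(\na u)u\bigr).
\end{array}\right.
\end{equation}
The unknowns are the density $\rho$, the velocity $u$ and the pressure $P$. The total energy is $E=e(\rho,P)+|u|^2/2$, and the viscous stress is given by
$$\S(Q):=\mu(Q+Q^T)+\lambda\tr Q\,\Id,\qquad \mu>0,\quad 2\mu+3\lambda\geq0.$$
We set $\nu:=\lambda+2\mu$. The internal energy $e$ is a smooth function on $]0,\infty[^2$ such that
\begin{equation}\label{KG}
G:=\frac1{\rho\,\pa_Pe}>0\qquad\hbox{and}\qquad K:=G\,(P-\rho^2\pa_\rho e)>0.
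\end{equation}
Here $K/\rho$ is the square of the sound speed. For an ideal gas with adiabatic exponent $\gamma>1$, one has $K=\gamma P$ and $G=\gamma-1$.

For any constant $\bar P>0$ and \emph{any} positive function $\rho_0$, the triple $(\rho_0(x),0,\bar P)$ is a steady solution of \eqref{NS}. If $\rho_0$ jumps across a surface, it is a \emph{contact discontinuity}. We ask whether such states are stable.

\medbreak
When heat conduction is present, a contact discontinuity spreads into a smooth, self-similar viscous contact wave. Its stability was proved by F. Huang, A. Matsumura and Z. Xin \cite{HMX} in one dimension and for small amplitude. Planar waves in $\R^3$ have been treated recently in \cite{HLWX,LL}. All these works rely on thermal diffusion.

Much less is known for \eqref{NS}. In one dimension, see T.-P. Liu and Y. Zeng \cite{LiuZeng} for the asymptotics near a constant state, and J. Li \cite{Li} for global existence. In $\R^3$, R. Duan and H. Ma \cite{DM} and Z. Tan and H. Wang \cite{TW} obtained global solutions for small and regular perturbations of a \emph{constant} state. Y. Guo, L.-A. Li, J. Wu and X. Xu \cite{GLWX} have just proved the stability of a rarefaction wave superposed with a viscous shock. They record as open the stability of wave patterns that contain a contact discontinuity \cite[Rem.~1.5]{GLWX}.

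Two other recent papers consider rough states with constant pressure. C. Faile, I. Lacroix-Violet and A. Vasseur \cite{FLV} study them as solutions of the Euler system, among vanishing dissipation limits. A. Vasseur and E. Zatorska \cite{VZ} prove their stability for a viscous two-fluid model, in Lebesgue norms and on each \emph{finite} time interval. To our knowledge, no result gives global existence and convergence near a contact discontinuity of \eqref{NS} in several dimensions, even a flat one of small amplitude.

\medbreak
Our first goal is to prove such a result, for arbitrary amplitude and general geometry. The starting point is the method of R. Danchin, F. Fanelli and M. Paicu \cite{DFP}, who solved the barotropic equations locally in time for discontinuous densities close to a constant. They subtract from $u$ the part generated by the pressure, in the spirit of D. Hoff \cite{Hoff95,Hoff02} and B. Haspot \cite{Haspot}. They bound that part in the Lipschitz norm by means of J.-Y. Chemin's striated regularity \cite{Chemin}, and they compare solutions in Lagrangian coordinates. The method has since been carried over to global barotropic flows with large bulk viscosity \cite{LZ}, and to heat-conducting flows for short times \cite{FM}.

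Our second goal is to show that tangential regularity plays a different role for \eqref{NS}. In the barotropic case, a bounded density suffices for existence and for uniform bounds \cite{Hoff95,DFP}. Here it does not.

\medbreak
Both points can be seen on a simpler model. Set $q:=P-\bar P$ and $\dot f:=\pa_tf+u\cdot\na f$. If inertia is neglected, then \eqref{NS} gives
$$\na u=\nu^{-1}\na^2\Delta^{-1}q\qquad\hbox{and}\qquad \dot q+\frac K\nu\,q=G\,\S(\na u):\na u.$$
The pressure is damped, whatever the density. However, the heating term is quadratic in singular integrals of $q$, and these are not bounded on $L^\infty$. Tangential regularity restores the missing bound. Since the density is not damped, keeping that regularity for all time requires $\na u\in L^1(\R_+;L^\infty)$.

Once inertia is restored, this last property becomes the main difficulty. Low frequencies are sound waves in a rough medium that is not homogeneous at infinity, so that Fourier analysis gives no decay. We shall obtain enough decay from energy estimates for the \emph{backward} acoustic system.

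\medbreak
Section~\ref{s:results} contains the statements. Section~\ref{s:tools} gathers the tools, including the estimates for sound waves in a rough moving medium. Global bounds are derived in Section~\ref{s:bounds}. Existence, uniqueness and convergence are proved in Section~\ref{s:lagr}, and norm inflation in Section~\ref{s:inflation}. A continuation criterion is proved in the Appendix.

\section{Main results}\label{s:results}

We write $\|\cdot\|_s$ for the norm of $L^s(\R^3)$, $L^r_T(E)$ for $L^r(0,T;E)$, and $\jp t:=1+t$. In terms of $(\rho,u,q)$, System \eqref{NS} reads
\begin{equation}\label{PS}
\left\{\begin{array}{l}
\dot\rho+\rho\dv u=0,\\[.5ex]
\rho\dot u=\dv\S(\na u)-\na q,\\[.5ex]
\dot q+K\dv u=h,\qquad h:=G\,\S(\na u):\na u,
\end{array}\right.
\end{equation}
where $K$ and $G$ are evaluated at $(\rho,\bar P+q)$. We shall see in Section~\ref{s:lagr} that the two forms are equivalent in the following class.

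\begin{defi}
A \emph{Lipschitz solution} on $[0,T]$ is a distributional solution of the Cauchy problem for \eqref{NS} such that $(\rho,P)$ ranges in a compact subset of $]0,\infty[^2$, and
$$q\in L^\infty_T(L^2),\qquad u\in L^\infty_T(H^1),\qquad \pa_tu\in L^2_T(L^2),\qquad \na u\in L^2_T(L^\infty).$$
The flow of $u$ is denoted by $\psi$.
\end{defi}

We use the notion of striated regularity of \cite{DFP}. Fix $p\in\,]3,6]$. If $X$ is a bounded vector field with $\na X\in L^p$ and $f\in L^\infty$, let $\pa_Xf:=\dv(fX)-f\dv X$. For a finite family $\cX$ of such fields, set
$$I(\cX):=\inf_{x\in\R^3}\,\max_{X,X'\in\cX}|X(x)\times X'(x)|^{1/2},\qquad
[\cX]:=\max_{X\in\cX}\bigl(\|X\|_\infty+\|\na X\|_p\bigr)+\frac1{I(\cX)},$$
and $\|\pa_\cX f\|_p:=\max_{X\in\cX}\|\pa_Xf\|_p$. The family is \emph{non-degenerate} if $I(\cX)>0$.

Finally, let $\iota:=0$ if $K$ and $G$ do not depend on $\rho$, as for an ideal gas, and $\iota:=1$ otherwise. Terms carrying the factor $\iota$ are to be omitted when $\iota=0$.

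\begin{thm}\label{t:global}
Fix $\bar P>0$, $0<\rho_-\leq\rho_+$, $p\in\,]3,6]$, $\beta\in\,]0,1/8[$ and $A\geq1$. There exist $\eps_0>0$ and $C>0$, depending only on these numbers and on $\mu,\lambda,e$, with the following property. Let the data $(\rho_0,u_0,\bar P+q_0)$ and the family $\cX_0$ satisfy
\begin{equation}\label{hyp:rho}
\rho_-\leq\rho_0\leq\rho_+,\qquad [\cX_0]+\iota\|\pa_{\cX_0}\rho_0\|_p\leq A,
\end{equation}
\begin{equation}\label{hyp:eps}
\eps:=\|u_0\|_{L^1\cap H^1}+\|q_0\|_{L^1\cap L^\infty}+\|\dv\S(\na u_0)-\na q_0\|_2+\|\pa_{\cX_0}q_0\|_p\leq\eps_0.
\end{equation}
Then \eqref{NS} has a unique Lipschitz solution on every interval $[0,T]$. The pair $(\rho,P)$ stays in $\cK:=[\rho_-/2,2\rho_+]\times[\bar P/2,2\bar P]$, and
\begin{equation}\label{est:main}
\sup_{t\geq0}\Bigl(\jp t^{\frac38}\|(u,q)\|_2+\jp t^{\frac34}\|u\|_\infty+\jp t^\beta\|q\|_\infty\Bigr)+\int_0^\infty\jp t^\beta\|\na u\|_\infty\,dt\leq C\eps.
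\end{equation}
\end{thm}

Neither smallness nor decay is asked of $\rho_0$. For an ideal gas, one may take for $\cX_0$ the canonical basis, and $\rho_0$ is then an arbitrary measurable function with values in $[\rho_-,\rho_+]$. The pressure may also be discontinuous. The third term of \eqref{hyp:eps} then requires its jump to be balanced by the viscous stress.

Our second result identifies the final state.

\begin{thm}\label{t:limit}
Under the hypotheses of Theorem~\ref{t:global}, there is a bi-Lipschitz homeomorphism $\psi_\infty$ of $\R^3$ such that
\begin{equation}\label{est:psi}
\|\psi_\infty-\Id\|_{W^{1,\infty}}\leq C\eps\qquad\hbox{and}\qquad\|\psi(t)-\psi_\infty\|_{W^{1,\infty}}\leq C\eps\jp t^{-\beta}.
\end{equation}
Let $\rho_\infty:=(\rho_0/\det\na\psi_\infty)\circ\psi_\infty^{-1}$. Then
$$\|\rho_\infty\circ\psi_\infty-\rho_0\|_\infty\leq C\eps,\qquad\|\rho(t)\circ\psi(t)-\rho_\infty\circ\psi_\infty\|_\infty\leq C\eps\jp t^{-\beta},$$
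and $\rho(t)\to\rho_\infty$ in $L^s_{loc}$ for all $s<\infty$. Moreover, for all $X_0\in\cX_0$ and $t\in[0,\infty]$,
\begin{equation}\label{est:tang}
\|\pa_{X_0}\psi-X_0\|_\infty+\|\na(\pa_{X_0}\psi-X_0)\|_p\leq C\eps,\qquad \iota\|\pa_{X_0}(\rho\circ\psi)\|_p\leq C.
\end{equation}
\end{thm}

The model case is the following one.

\begin{col}\label{c:contact}
Let $\Omega$ be a smooth open set which is bounded, or coincides with a half-space outside a ball. Let $\rho_0=\rho_1\mathbf 1_\Omega+\rho_2\mathbf 1_{\Omega^c}$, where $\rho_1,\rho_2$ are arbitrary positive constants. If $\eps':=\|(u_0,q_0)\|_{L^1\cap H^2}$ is small enough, then Theorems~\ref{t:global} and \ref{t:limit} apply. For all $t\in[0,\infty]$, the map $\psi(t)$ is within $C\eps'$ of the identity in $C^{1,1/2}(\pa\Omega)$. The density is within $C\eps'$ of $\rho_1$ in $\psi(t,\Omega)$, and of $\rho_2$ in the complement.
\end{col}

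Thus the jump persists forever, and the solution converges to another contact discontinuity. By contrast, in the barotropic setting of \cite{Hoff02}, density jumps decay exponentially.

Our last result says that the last term of \eqref{hyp:eps} cannot be removed, even near a constant state.

\begin{thm}\label{t:inflation}
Consider an ideal gas, and fix constants $\bar\rho,\bar P>0$. For every $\delta>0$, there exist $u_0,q_0\in C_c^\infty(\R^3)$ with
$$\|u_0\|_{L^1\cap H^1}+\|q_0\|_{L^1\cap L^\infty}\leq\delta\qquad\hbox{and}\qquad\dv\S(\na u_0)-\na q_0=0,$$
and a time $T\leq\delta$, such that the Lipschitz solution with data $(\bar\rho,u_0,\bar P+q_0)$ exists on $[0,T]$ and satisfies $\|P(T)\|_\infty\geq1/\delta$.
\end{thm}

Let us say what is left open.
\begin{enumerate}
\item We treat the contact discontinuity on its own. Its superposition with shocks or rarefaction waves, which is also part of the question raised in \cite{GLWX}, is not considered.
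\item The rates in \eqref{est:main} hold for all media satisfying \eqref{hyp:rho}, and we do not claim that they are optimal. Near a constant state, the $L^2$ rate for regular data is $t^{-3/4}$, see \cite{DM}.
\item In two dimensions, our method does not give enough decay to make $\|\na u\|_\infty$ integrable in time.
\end{enumerate}

\section{Tools}\label{s:tools}

We agree that $(\na v)_{ij}=\pa_jv_i$ and $Q:Q'=\sum Q_{ij}Q'_{ij}$. We also set $Df:=\dot f$, $\cL v:=-\dv\S(\na v)$ and
$$a(v):=\int\S(\na v):\na v=\mu\|\curl v\|_2^2+\nu\|\dv v\|_2^2\geq\mu\|\na v\|_2^2.$$
The following identities will be used without comment:
$$\frac d{dt}\int f=\int(\dot f+f\dv u),\qquad\frac d{dt}\int\rho f=\int\rho\dot f,\qquad D\na v=\na\dot v-\na v\,\na u.$$
So will the Gagliardo-Nirenberg inequality $\|v\|_\infty\les\|\na v\|_2^{1/2}\|\na v\|_6^{1/2}$, for $v\in L^6$.

\subsection{Regular solutions and the modified velocity}

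A pair $(v,r)$ is called \emph{regular} on $[0,T]$ if
$$r\in C([0,T];H^3)\cap C^1([0,T];H^2),\quad v\in C([0,T];H^3)\cap L^2_T(H^4),\quad\pa_tv\in C([0,T];H^1)\cap L^2_T(H^2).$$
A solution of \eqref{PS} is regular if $\rho$ and $P$ are bounded away from zero, $(u,q)$ is regular, and $\rho-\bar\rho$ has the regularity of $q$ for some constant $\bar\rho>0$.

\begin{prop}\label{p:local}
Let $(\rho_0-\bar\rho,u_0,q_0)\in H^3$, with $(\rho_0,P_0)$ ranging in a compact subset of $]0,\infty[^2$.
\begin{enumerate}
\item[(i)] System \eqref{PS} has a unique regular solution on a time interval whose length depends only on that compact set and on the $H^3$ norm of the data.
\item[(ii)] Let $T^*$ be the maximal time of existence. If $(\rho,P)$ stays in a compact subset of $]0,\infty[^2$ on $[0,T^*[$, and $\na u\in L^2(0,T^*;L^\infty)$, then $T^*=\infty$.
\end{enumerate}
\end{prop}

Part (i) is the classical existence theorem for symmetric hyperbolic-parabolic systems \cite{VH}, \cite[Chap.~2]{Kaw}. The same theory solves the linear system \eqref{lin} below in the regular class, for data in $H^3$. Part (ii) is proved in the Appendix.

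Suppose now that $\dv\S(\na v)-\na r=\rho\dot v$, with $(v,r)$ regular and $\rho$ bounded. Following \cite{DFP}, but with the homogeneous operator, we define the \emph{modified velocity} $w$ and the \emph{effective flux} $F$ by
$$w:=v-\nu^{-1}\na\Delta^{-1}r\qquad\hbox{and}\qquad F:=\nu\dv w=\nu\dv v-r.$$
Then $-\cL w=\rho\dot v$. With $\cR:=\na^2\Delta^{-1}$, we get
\begin{equation}\label{ell}
\na v=\na w+\nu^{-1}\cR r,\qquad\|\na^2w\|_s+\|\na F\|_s\les\|\dot v\|_s\quad(2\leq s\leq6).
\end{equation}
In particular,
\begin{equation}\label{ell6}
\|\na F\|_2+\|F\|_6\les\|\dot v\|_2\qquad\hbox{and}\qquad\|\na v\|_6\les\|\dot v\|_2+\|r\|_6.
\end{equation}

The flux reveals a damping term in the pressure equation. If $\dot f+\nu^{-1}Kf=k$, with $K\geq c_0>0$ and $\|\dv u\|_{L^1_T(L^\infty)}\leq1$, then integration along the flow gives, for $1\leq s\leq\infty$,
\begin{equation}\label{damp}
\|f(t)\|_s\les e^{-ct}\|f(0)\|_s+\int_0^te^{-c(t-t')}\|k(t')\|_s\,dt',\qquad c:=c_0/\nu.
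\end{equation}

\subsection{Sound waves in a rough moving medium}

Let $(\rho,u,K)$ come from a regular solution on $[0,T]$, possibly after time reversal, and let $B$ be either $0$ or $G\,\S(\na u)$. We consider the linear system
\begin{equation}\label{lin}
\rho\dot v=\dv\Sigma,\qquad\Sigma:=\S(\na v)-r\,\Id,\qquad\dot r+K\dv v=B:\na v.
\end{equation}
We assume that $c_0\leq\rho,K\leq1/c_0$, and set
\begin{equation}\label{delta}
\delta:=\|u\|_{L^\infty_T(L^3)}+\|\na u\|_{L^2_T(L^3)}+\|\dot u\|_{L^1_T(L^3)}+\|(\dv u,\dot K)\|_{L^1_T(L^\infty)}+\|B\|_{L^2_T(L^3\cap L^\infty)}.
\end{equation}
No space derivative of $\rho$ or $K$ appears in $\delta$. There is no time weight either, so that $\delta$ is unchanged by time reversal and does not increase on subintervals. Let
$$\|(v,r)\|_Z:=\|v\|_{H^1}+\|r\|_{L^2\cap L^6}\qquad\hbox{and}\qquad Y:=\|\dot v\|_2+\|\dv v\|_2+\|r\|_6.$$

\begin{prop}\label{p:lin}
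There exist $\delta_0,C>0$, depending only on $c_0,\mu,\lambda$, such that the following holds if $\delta\leq\delta_0$. Any regular solution of \eqref{lin} satisfies, with $Z_0:=\|(v,r)(0)\|_Z$,
\begin{gather}
\|(v,r)\|_{L^\infty_T(Z)}+\|\na v\|_{L^2_T(L^2\cap L^6)}+\|Y\|_{L^2_T}\leq CZ_0,\label{la}\\
\|t^{1/2}Y\|_{L^\infty_T}+\|t^{1/2}\na\dot v\|_{L^2_T(L^2)}\leq CZ_0,\label{lb}\\
\|Y\|_{L^\infty_T}+\|\na\dot v\|_{L^2_T(L^2)}\leq C\bigl(Z_0+\|\dot v(0)\|_2\bigr),\label{lc}\\
\|\na v(t)\|_2\leq Ct^{-1/4}Z_0\qquad\hbox{and}\qquad\|v(t)\|_\infty\leq Ct^{-3/8}Z_0.\label{ld}
\end{gather}
\end{prop}

\begin{proof}
We use Hoff's energy functionals \cite{Hoff95}, with one correction in Step 3. Set
$$\kappa:=1/K,\qquad g:=\dot\kappa+\kappa\dv u,\qquad\theta:=\dv v,\qquad b:=\|\na u\|_3+\|B\|_3.$$
Then $\|g\|_{L^1_T(L^\infty)}+\|b\|_{L^2_T}\les\delta$. By \eqref{ell6}, we have $\|\na F\|_2+\|F\|_6+\|\na v\|_6\les Y$.

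\smallbreak\noindent\emph{Step 1: three identities.} Testing \eqref{lin} with $(v,\kappa r)$ gives
\begin{equation}\label{E0}
\frac12\frac d{dt}\int(\rho|v|^2+\kappa r^2)+a(v)=\int\Bigl(\frac12gr^2+\kappa r\,B:\na v\Bigr).
\end{equation}
Next, $\int\rho|\dot v|^2=-\int\Sigma:(D\na v+\na v\,\na u)$. Hence
\begin{equation}\label{E1}
\frac d{dt}\Bigl(\frac12a(v)-\int r\theta\Bigr)+\int\rho|\dot v|^2=-\int\dot r\,\theta+O\Bigl(\int|\na u||\na v|(|\na v|+|r|)\Bigr).
\end{equation}
Finally, the mass equation yields
$$\rho D\dot v_i=\pa_t(\rho\dot v_i)+\dv(\rho\dot v_iu)=\pa_j\bigl(\dot\Sigma_{ij}+\Sigma_{ij}\dv u-\Sigma_{ik}\pa_ku_j\bigr),$$
and $\dot\Sigma=\S(\na\dot v)-\S(\na v\,\na u)-\dot r\,\Id$. Testing with $\dot v$, we get
\begin{equation}\label{E2}
\frac12\frac d{dt}\int\rho|\dot v|^2+a(\dot v)=\int\dot r\dv\dot v+O\Bigl(\int|\na u|(|\na v|+|r|)|\na\dot v|\Bigr).
\end{equation}

\smallbreak\noindent\emph{Step 2: proof of \eqref{la}.} The time integral of the right-hand side of \eqref{E0} is at most $C\delta(\|r\|_{L^\infty_T(L^2)}^2+\|\na v\|^2_{L^2_T(L^2)})$. For small $\delta$, we deduce that
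$$\|(v,r)\|_{L^\infty_T(L^2)}+\|\na v\|_{L^2_T(L^2)}\les Z_0.$$
The right-hand side of \eqref{E1} is at most $C(\|\na v\|_2^2+b\|\na v\|_2Y)$. Thus
$$\|\na v\|_{L^\infty_T(L^2)}^2+\|\dot v\|^2_{L^2_T(L^2)}\les Z_0^2+\delta\|\na v\|_{L^\infty_T(L^2)}\|Y\|_{L^2_T}.$$
Since $\dot r+\nu^{-1}Kr=-\nu^{-1}KF+B:\na v$, Inequality \eqref{damp} gives
\begin{equation}\label{r6}
\|r(t)\|_6\les e^{-ct}Z_0+\int_0^te^{-c(t-t')}\bigl(\|\dot v\|_2+\|B\|_\infty Y\bigr)\,dt'.
\end{equation}
Therefore $\|r\|_{L^2_T(L^6)}+\|r\|_{L^\infty_T(L^6)}\les Z_0+\|\dot v\|_{L^2_T(L^2)}+\delta\|Y\|_{L^2_T}$. Together, these three bounds imply \eqref{la} for small $\delta$.

\smallbreak\noindent\emph{Step 3: the term $\int\dot r\dv\dot v$.} We have $\dv\dot v=\dot\theta+\theta\dv u+N$, where $N:=N(u,v)$ and
$$N(u,v):=\tr(\na v\,\na u)-\dv u\dv v=\dv(u\cdot\na v-u\dv v).$$
With $f:=B:\na v$, it follows that
$$\int\dot r\dv\dot v=\int f\dv\dot v-\frac12\frac d{dt}\int K\theta^2+\frac12\int(\dot K-K\dv u)\theta^2-\int K\theta N.$$
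Note that $\|f\|_2+\|N\|_2\les bY$ and $\|\dot\theta\|_2\les\|\na\dot v\|_2+bY$.

A direct bound on the last integral would require $\na u\in L^1_T(L^3)$, which we shall not have uniformly in $T$. Instead, we write $-K\theta=\nu\dot\theta-f-\dot F$ and integrate by parts in time:
$$-\int K\theta N=\int(\nu\dot\theta-f)N-\frac d{dt}\int FN+\int F(\dot N+N\dv u).$$
Now $\dot N=N(\dot u,v)+N(u,\dot v)+O(|\na u|^2|\na v|)$. The divergence form of $N$ gives
$$\Bigl|\int FN\Bigr|\les\|\na F\|_2\|u\|_3\|\na v\|_6\les\delta Y^2\qquad\hbox{and}\qquad\Bigl|\int FN(\dot u,v)\Bigr|\les\|\dot u\|_3Y^2.$$
(The divergence structure of this term is also used against the flux in the two-dimensional theory, see \cite{HL}.) By H\"older's inequality,
$$\Bigl|\int FN(u,\dot v)\Bigr|\les bY\|\na\dot v\|_2\qquad\hbox{and}\qquad\int|F||\na u|^2|\na v|\les b^2Y^2.$$
The error term in \eqref{E2} is also at most $CbY\|\na\dot v\|_2$. Hence the functional
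$$\mathcal E:=\frac12\int(\rho|\dot v|^2+K\theta^2)+\int FN$$
satisfies
\begin{equation}\label{E3}
\frac d{dt}\mathcal E+\frac\mu2\|\na\dot v\|_2^2\les\bigl(b^2+\|\dot u\|_3+\|(\dv u,\dot K)\|_\infty\bigr)Y^2.
\end{equation}
The factor in front of $Y^2$ has $L^1_T$ norm $O(\delta)$. Furthermore,
$$\frac{c_0}2\bigl(\|\dot v\|_2^2+\|\theta\|_2^2\bigr)-C\delta Y^2\leq\mathcal E\leq CY^2.$$

\smallbreak\noindent\emph{Step 4: conclusion.} Let $Y_*:=\|t^{1/2}Y\|_{L^\infty_T}$. Multiplying \eqref{E3} by $t$, integrating and using \eqref{la}, we find
$$\|t^{1/2}(\dot v,\theta)\|_{L^\infty_T(L^2)}^2+\|t^{1/2}\na\dot v\|_{L^2_T(L^2)}^2\les Z_0^2+\delta Y_*^2.$$
Split the integral in \eqref{r6} at $t/2$, and use \eqref{la} on the first half. This gives
$$t^{1/2}\|r(t)\|_6\les Z_0+\|t^{1/2}\dot v\|_{L^\infty_T(L^2)}+\delta Y_*,$$
and \eqref{lb} follows. Integrating \eqref{E3} without weight, and bounding $\|r\|_6$ by \eqref{la}, gives \eqref{lc}. Finally, $a(v)=\int(r\theta-\rho\dot v\cdot v)\les Z_0Y$. Hence
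\begin{equation}\label{vinf}
\|\na v\|_2\les Z_0^{1/2}Y^{1/2}\qquad\hbox{and}\qquad\|v\|_\infty\les Z_0^{1/4}Y^{3/4},
\end{equation}
so that \eqref{ld} follows from \eqref{lb}.
\end{proof}

\subsection{Tangential regularity}

Let $\cR_\eta:=\na^2(\Delta-\eta)^{-1}$ for $\eta>0$. We quote two estimates from \cite[Subsection 2.3 and Appendix]{DFP}. Let $3<p<\infty$, let $\cX$ be non-degenerate, let $X\in\cX$, and let $f\in L^\infty$ satisfy $\|\pa_\cX f\|_p<\infty$. Then
\begin{align}
\|\cR_1f\|_\infty&\leq C_1\bigl(\|f\|_\infty+\|\pa_\cX f\|_p\bigr),\label{dfp1}\\
\|\pa_X\cR_1f\|_p&\leq C_2\Bigl(\|\pa_Xf\|_p+\|\na X\|_p\bigl(\|f\|_\infty+\|\cR_1f\|_\infty\bigr)\Bigr),\label{dfp2}
\end{align}
where $C_1$ depends only on $p$ and on a bound for $[\cX]$, and $C_2$ only on $p$.

For large times, we need the homogeneous version.

\begin{lem}\label{l:tang}
Let $2\leq\ell<\infty$ and $p\in\,]3,6]$. For $f\in H^3$,
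$$\|\cR f\|_\infty+\|\pa_\cX\cR f\|_p\leq C\bigl(\|f\|_{L^\ell\cap L^\infty}+\|\pa_\cX f\|_p\bigr),$$
where $C$ depends only on $\ell$, $p$ and a bound for $[\cX]$.
\end{lem}

\begin{proof}
We have $\cR_\eta=\cR-\eta(\eta-\Delta)^{-1}\cR$. Since $(1-\Delta)^{-1}\cR$ maps $L^\ell$ to $L^\infty$, the bound for $\cR f$ follows from \eqref{dfp1}. By dilation of $f$ and $X$, Inequality \eqref{dfp2} holds for every $\cR_\eta$, with the same constant. Now $\|\cR_\eta f\|_\infty\leq2\|\cR f\|_\infty$, and $\cR_\eta f\to\cR f$ in $H^3$ as $\eta\to0$. Hence \eqref{dfp2} holds for $\cR$.
\end{proof}

\section{Global bounds for regular solutions}\label{s:bounds}

In this section, constants depend only on the parameters listed in Theorem~\ref{t:global}.

\begin{prop}\label{p:apriori}
Assume \eqref{hyp:rho} and \eqref{hyp:eps} with $\eps_0$ small enough, and let $(\rho_0-\rho_-,u_0,q_0)\in H^3$. Then the regular solution is global, $(\rho,P)$ stays in $\cK$, and \eqref{est:main} and \eqref{est:tang} hold for finite times. Moreover,
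\begin{gather}
\|u\|_{L^\infty(\R_+;H^1)}+\|\dot u\|_{L^2(\R_+;H^1)}+\|\na u\|_{L^2(\R_+;L^\infty)}\leq C\eps,\label{extra}\\
\|\psi(t)-\psi(\tau)\|_{W^{1,\infty}}\leq C\eps\jp\tau^{-\beta}\qquad\hbox{for }\ 0\leq\tau\leq t.\label{cauchy}
\end{gather}
\end{prop}

\subsection{The bootstrap assumptions}

Let $\cX(t)$ be the family of the fields $X:=(\pa_{X_0}\psi)\circ\psi^{-1}$, with $X_0\in\cX_0$. Since $(\pa_Xf)\circ\psi=\pa_{X_0}(f\circ\psi)$, the operators $\pa_X$ and $D$ commute.

Fix $\ell<\infty$ such that $\frac3{2\ell}<\frac18-\beta$, and define $m\in\,]2,3[$ by $\frac1m=\frac13+\frac1\ell$. Set
$$\Phi:=\|\dot u\|_m+\|\dot u\|_6,\qquad\Pi:=\|q\|_{L^\ell\cap L^\infty}+\|\pa_\cX q\|_p,\qquad\Theta:=\Phi+\Pi,$$
and, for $T<T^*$,
$$M:=\sup_{[0,T]}\jp t^{3/8}\|(u,q)\|_Z,\qquad
\Lambda:=M+\|\na u\|_{L^2_T(L^2)}+\|\jp t^\beta\Theta\|_{L^1_T\cap L^2_T}+\|\jp t^\beta\Pi\|_{L^\infty_T}.$$
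We assume that, on $[0,T]$,
\begin{equation}\label{boot}
(\rho,P)\in\cK,\qquad[\cX]+\iota\|\pa_\cX\rho\|_p\leq2A,\qquad\Lambda\leq\Lambda_0,
\end{equation}
where $\Lambda_0\leq1$ is a small constant. We shall prove that $\Lambda\leq C\eps$, and that the first two conditions are then strictly improved.

Let $w$ and $F$ correspond to $(u,q)$. By \eqref{ell} and Sobolev embeddings,
\begin{equation}\label{Phi}
\|(\na w,F)\|_{L^\ell\cap L^\infty}+\|(\na^2w,\na F)\|_p+\|\dot u\|_3\les\Phi.
\end{equation}
Lemma~\ref{l:tang} and the identity $\na u=\na w+\nu^{-1}\cR q$ then give
\begin{equation}\label{lip}
\|\na u\|_{L^\ell\cap L^\infty}+\|\pa_\cX\na u\|_p\les\Theta.
\end{equation}

The pair $(u,q)$ solves \eqref{lin} with $B=G\,\S(\na u)$, and $|\dot K|\les|\na u|+|\na u|^2$. By \eqref{Phi} and \eqref{lip}, the quantity \eqref{delta} is at most $C\Lambda$. For small $\Lambda_0$, Proposition~\ref{p:lin} thus applies on every subinterval of $[0,T]$, in both directions of time.

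\subsection{Decay by duality}

We first apply Proposition~\ref{p:lin} from time $0$. With \eqref{vinf}, we get
\begin{equation}\label{unif}
\|(u,q)\|_{L^\infty_T(Z)}+\|u\|_{L^\infty_T(L^\infty)}+\|\na u\|_{L^2_T(L^2)}+\|\dot u\|_{L^2_T(H^1)}\les\eps.
\end{equation}
Next, let $1\leq s\leq T$ and $\cI_s:=[s,2s]\cap[0,T]$. Applying the proposition from time $s/2$ gives
\begin{gather}
\|\na u\|_{L^2(\cI_s;L^2\cap L^6)}+\|q\|_{L^2(\cI_s;L^6)}+\|\dot u\|_{L^2(\cI_s;L^2)}+s^{1/2}\|\dot u\|_{L^2(\cI_s;L^6)}\les Ms^{-3/8},\label{dyad}\\
\|\na u(s)\|_2+\|q(s)\|_6\les Ms^{-5/8}\qquad\hbox{and}\qquad\|u(s)\|_\infty\les Ms^{-3/4}.\label{point}
\end{gather}

It remains to prove the decay of the $L^2$ norm. We use the classical duality between $L^1\to L^2$ and $L^2\to L^\infty$ bounds. Fix $\tau\in[2,T]$, and let $(\phi,\zeta)$ solve on $[0,\tau]$ the backward problem
$$\rho\dot\phi+\dv\S(\na\phi)+\na\zeta=0,\qquad\dot\zeta+K\dv\phi=0,\qquad(\phi,\zeta)(\tau)=(u,q)(\tau).$$
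Then $(\phi,-\zeta)(\tau-t)$ solves \eqref{lin} with $B=0$, for the coefficients $(\rho,-u,K)(\tau-t)$. Since $\|(u,q)(\tau)\|_Z\leq M\tau^{-3/8}$, Proposition~\ref{p:lin} gives
\begin{equation}\label{adj}
\|\phi(0)\|_\infty\les M\tau^{-3/4}\qquad\hbox{and}\qquad\|\zeta(t)\|_6\les M\tau^{-3/8}\jp{\tau-t}^{-1/2}.
\end{equation}
With $\kappa$ and $g$ as in the proof of that proposition, the linear terms cancel in
$$\frac d{dt}\int(\rho u\cdot\phi+\kappa q\zeta)=\int\sigma\zeta,\qquad\sigma:=gq+\kappa h.$$
As $q$ is bounded, we have
\begin{equation}\label{sigma}
|\sigma|\les|\na u|\,(|q|+|\na u|).
\end{equation}
Hence $\|\sigma\|_{6/5}\les\|\na u\|_2(\|q\|_3+\|\na u\|_3)$. Interpolating between $L^2$ and $L^6$, we deduce from \eqref{dyad} that $\|q\|_{L^2(\cI_s;L^3)}\les Ms^{-1/8}$. Therefore
$$\int_{\cI_s}\|\sigma\|_{6/5}\,dt\les M^2s^{-1/2}.$$
By \eqref{la}, the integral over $[0,1]$ is $O(M^2)$. Splitting at $\tau/2$ and summing over dyadic intervals, we find
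$$\int_0^\tau\jp{\tau-t}^{-1/2}\|\sigma\|_{6/5}\,dt\les M^2\tau^{-1/2}.$$
Consequently, by \eqref{adj},
$$\|(u,q)(\tau)\|_2^2\les\|u_0\|_1\|\phi(0)\|_\infty+\|q_0\|_{6/5}\|\zeta(0)\|_6+M^3\tau^{-7/8}\les(\eps+M^2)M\tau^{-3/4}.$$
Combining with \eqref{point}, we get
$$\jp\tau^{3/8}\|(u,q)(\tau)\|_Z\leq C\sqrt{(\eps+M^2)M}+C\tau^{-1/4}M.$$
Choose $\tau_0\geq2$ such that $C\tau_0^{-1/4}\leq1/4$, and use \eqref{unif} for times smaller than $\tau_0$. We obtain $M\leq M/2+C(\eps+M^2)$. For small $\Lambda_0$, this gives
\begin{equation}\label{M}
M\les\eps.
\end{equation}

Now $\|\dot u\|_m\leq\|\dot u\|_2^{\frac12+\frac3\ell}\|\dot u\|_6^{\frac12-\frac3\ell}$. Hence \eqref{dyad} and \eqref{M} imply
$$\|\Phi\|_{L^1(\cI_s)}\les\eps s^{-\frac18+\frac3{2\ell}}\qquad\hbox{and}\qquad\|\Phi\|_{L^2(\cI_s)}\les\eps s^{-\frac38}.$$
We use \eqref{unif} on $[0,1]$ and sum over dyadic intervals. By the choice of $\ell$,
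\begin{equation}\label{Phiint}
\|\jp t^\beta\Phi\|_{L^1_T\cap L^2_T}\les\eps.
\end{equation}

\subsection{Bounds for the pressure}

We have $\dot q+\nu^{-1}Kq=-\nu^{-1}KF+h$. By \eqref{Phi} and \eqref{lip}, the right-hand side is at most $C(\Phi+\Theta^2)$ in $L^\ell\cap L^\infty$. Since $\jp t\leq\jp{t-t'}\jp{t'}$, Inequalities \eqref{damp} and \eqref{Phiint} give
$$\|\jp t^\beta q\|_{(L^1_T\cap L^\infty_T)(L^\ell\cap L^\infty)}\les\eps+\Lambda^2.$$
As $\nu\dv u=F+q$, it follows that $\|\jp t^\beta\dv u\|_{L^1_T(L^\infty)}\les\eps+\Lambda^2$.

Next, we apply $\pa_X$ to the pressure equation:
$$D\pa_Xq+\frac K\nu\pa_Xq=-\frac K\nu\pa_XF-\pa_XK\dv u+\pa_Xh.$$
By \eqref{boot},
$$\|(\pa_XK,\pa_XG)\|_p\les\iota\|\pa_X\rho\|_p+\|\pa_Xq\|_p\les1.$$
This is the only place where tangential regularity of the density is used. By \eqref{Phi} and \eqref{lip}, the right-hand side of the equation is at most $C(\Phi+\|\dv u\|_\infty+\Theta^2)$ in $L^p$. Using \eqref{damp} again, we conclude that
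$$\|\jp t^\beta\Pi\|_{L^1_T\cap L^\infty_T}\les\eps+\Lambda^2.$$
Together with \eqref{unif}, \eqref{M} and \eqref{Phiint}, this gives $\Lambda\les\eps+\Lambda^2$. Hence $\Lambda\les\eps$ if $\Lambda_0$ is small enough.

\subsection{Bounds for the density and the vector fields}

By \eqref{lip}, we now have $\|\jp t^\beta\na u\|_{L^1_T(L^\infty)}\les\eps$. Since $\pa_t\na\psi=(\na u\circ\psi)\na\psi$, it follows that
\begin{equation}\label{gradpsi}
\|\na\psi(t)-\na\psi(\tau)\|_\infty\les\eps\jp\tau^{-\beta}\qquad\hbox{for }\ 0\leq\tau\leq t\leq T.
\end{equation}
We have $\rho\circ\psi=\rho_0/\det\na\psi$ and $\|q\|_\infty\les\eps$. So $(\rho,P)$ stays in the interior of $\cK$ if $\eps_0$ is small.

Next, $\pa_t(\pa_{X_0}\psi)=(\pa_Xu)\circ\psi$, and
$$\|\pa_Xu\|_\infty+\|\na\pa_Xu\|_p\les\bigl(\|X\|_\infty+\|\na X\|_p\bigr)\|\na u\|_\infty+\|\pa_X\na u\|_p\les\Theta.$$
This proves the first bound of \eqref{est:tang}. With \eqref{gradpsi}, it implies $[\cX(t)]\leq[\cX_0]+C\eps$. If $\iota=1$, the equation $D\pa_X\rho=-\pa_X\rho\dv u-\rho\,\pa_X\dv u$ and \eqref{lip} give
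$$\|\pa_\cX\rho\|_p\leq\|\pa_{\cX_0}\rho_0\|_p+C\eps.$$

All conditions in \eqref{boot} are thus strictly improved for small $\eps_0$. They hold strictly at $T=0$, and the quantities involved are continuous in $T$. Hence they hold for all $T<T^*$, and $T^*=\infty$ by Proposition~\ref{p:local}. Estimates \eqref{est:main}, \eqref{est:tang} and \eqref{extra} follow from the above bounds.

\subsection{Bounds for the displacement}

It remains to prove \eqref{cauchy} in the $L^\infty$ norm. Our bound for $\|u\|_\infty$ is not integrable in time, so we use a cancellation. Let $1\leq\tau\leq t\leq2\tau$ and $U(x):=\int_\tau^tu(s,x)\,ds$. We already know that
$$\|\na U\|_\infty\les\eps\tau^{-\beta}\qquad\hbox{and}\qquad\|\na U\|_2\les\eps\tau^{1/8}.$$
Let $\mathbb P$ be the Leray projector and $\mathbb Q:=\Id-\mathbb P$. Integrating the momentum equation in time gives
$$\mu\Delta\mathbb PU=\mathbb P\Bigl([\rho u]_\tau^t+\dv\int_\tau^t\rho u\otimes u\,ds\Bigr).$$
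By \eqref{dyad}, \eqref{point} and \eqref{M},
$$\|\na\mathbb PU\|_6\les\|[\rho u]_\tau^t\|_2+\int_\tau^t\|u\|_6\|u\|_\infty\,ds\les\eps\tau^{-3/8}.$$
Hence $\|\mathbb PU\|_\infty\les\|\na\mathbb PU\|_2^{1/2}\|\na\mathbb PU\|_6^{1/2}\les\eps\tau^{-1/8}$.

The pressure equation can be written as $\dv u=-\pa_t(\kappa q)-\dv(\kappa qu)+\sigma$. With \eqref{sigma}, it gives
$$\|\mathbb QU\|_6\les\|[\kappa q]_\tau^t\|_2+\int_\tau^t\Bigl(\|q\|_\infty\|u\|_6+\|\na u\|_\infty\|(q,\na u)\|_2\Bigr)ds\les\eps\tau^{-3/8}.$$
The average of $|U|$ on any unit ball is therefore $O(\eps\tau^{-1/8})$. In view of the bound for $\na U$, we get $\|U\|_\infty\les\eps\tau^{-\beta}$.

Finally,
$$\psi(t,y)-\psi(\tau,y)=U(\psi(\tau,y))+\int_\tau^t\bigl(u(s,\psi(s,y))-u(s,\psi(\tau,y))\bigr)\,ds.$$
Gronwall's lemma gives $\|\psi(t)-\psi(\tau)\|_\infty\les\eps\tau^{-\beta}$. Summing over dyadic intervals, and using \eqref{unif} on $[0,1]$, completes the proof of Proposition~\ref{p:apriori}.\qed

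\section{Existence, uniqueness and large time behavior}\label{s:lagr}

\subsection{Lagrangian formulation}

Consider a Lipschitz solution. Since $u\in L^2_T(W^{1,\infty})$, its flow is bi-Lipschitz. Also $\dot u\in L^2_T(L^2)$, so the momentum equation reads $\rho\dot u=\dv\S(\na u)-\na q$ and may be multiplied by $u$. Subtracting the resulting kinetic energy balance, we see that the last equation of \eqref{NS} is equivalent to
$$\pa_t(\rho e)+\dv(\rho eu)=\S(\na u):\na u-P\dv u.$$
Hence $\rho$ and $e$ are absolutely continuous along almost every trajectory. By \eqref{KG} and the chain rule, this equation is equivalent to the last one of \eqref{PS}.

Set $\tilde f:=f\circ\psi$, $H:=\na\psi$ and $J:=\det H$. Then $\tilde\rho=\rho_0/J$, and \eqref{NS} is equivalent to
\begin{equation}\label{LS}
\left\{\begin{array}{l}
\pa_tH=\na\tilde u,\\[.5ex]
\rho_0\,\pa_t\tilde u=\dv\Bigl(J\bigl(\S(\na\tilde u\,H^{-1})-\tilde q\,\Id\bigr)H^{-T}\Bigr),\\[.5ex]
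\pa_t\tilde q=-K\tr(\na\tilde u\,H^{-1})+G\,\S(\na\tilde u\,H^{-1}):(\na\tilde u\,H^{-1}),
\end{array}\right.
\end{equation}
where $K$ and $G$ are evaluated at $(\rho_0/J,\bar P+\tilde q)$.

\subsection{A stability estimate}

As in \cite{Hoff06,DFP}, we compare two solutions in these coordinates. We add a weight because the densities do not decay. Let $\omega(y):=\exp(-\sqrt{1+|y|^2})$, and let $\delta f:=f^1-f^2$.

\begin{lem}\label{l:stab}
Two Lipschitz solutions on $[0,T]$ satisfy
\begin{multline*}
\|\omega(\delta\tilde u,\delta H,\delta\tilde q)\|_{L^\infty_T(L^2)}+\|\omega\na\delta\tilde u\|_{L^2_T(L^2)}\\
\leq C\Bigl(\|\omega(\delta\rho_0,\delta u_0,\delta q_0)\|_2+\|\omega\,\delta\rho_0\|_3\|\dot u^2\|_{L^2_T(L^6)}\Bigr),
\end{multline*}
the last term being absent if $\delta\rho_0=0$. The constant depends only on the coefficients of the system, on $T$, on a compact set containing the values of $(\rho^i,P^i)$, and on a bound for $\|\na u^i\|_{L^2_T(L^\infty)}$.
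\end{lem}

\begin{proof}
Let $L:=1+\|\na u^1\|_\infty+\|\na u^2\|_\infty$, which is in $L^2_T$. The matrices $H_i^{\pm1}$ are bounded. Subtracting the two systems \eqref{LS} gives $\pa_t\delta H=\na\delta\tilde u$ and
\begin{gather*}
\rho_0^1\pa_t\delta\tilde u-\dv\bigl(J_1\S(\na\delta\tilde u\,H_1^{-1})H_1^{-T}\bigr)=\dv R-\delta\rho_0\,\pa_t\tilde u^2,\qquad|R|\les L|\delta H|+|\delta\tilde q|,\\
|\pa_t\delta\tilde q|\les L^2\bigl(|\delta\rho_0|+|\delta H|+|\delta\tilde q|\bigr)+L|\na\delta\tilde u|.
\end{gather*}
Test the velocity equation with $\omega^2\delta\tilde u$. For $V:=\omega\,\delta\tilde u$, a change of variables gives
$$\int J_1\S(\na V\,H_1^{-1}):(\na V\,H_1^{-1})=a(V\circ\psi_1^{-1})\geq c\|\na V\|_2^2.$$
Since $|\na\omega|\leq\omega$, the terms in which a derivative falls on $\omega$ are of lower order. Set
$$\mathcal D:=\int\omega^2\bigl(\rho_0^1|\delta\tilde u|^2+|\delta H|^2+|\delta\tilde q|^2\bigr).$$
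By Young's inequality,
$$\frac d{dt}\mathcal D+c\|\omega\na\delta\tilde u\|_2^2\les L^2\bigl(\mathcal D+\|\omega\,\delta\rho_0\|_2^2\bigr)+\|\omega\,\delta\rho_0\,\pa_t\tilde u^2\|_2^2.$$
We conclude with H\"older's inequality and Gronwall's lemma.
\end{proof}

\subsection{Proof of Theorems~\ref{t:global} and \ref{t:limit}}

Uniqueness follows from Lemma~\ref{l:stab}.

For existence, let $(j_n)$ be a standard sequence of nonnegative mollifiers. Let $\chi\in C_c^\infty$ satisfy $0\leq\chi\leq1$, with $\chi=1$ near the origin. Set
$$\rho_0^n:=\rho_-+\chi(\cdot/n)\,(j_n*\rho_0-\rho_-),\qquad u_0^n:=j_n*u_0,\qquad q_0^n:=j_n*q_0.$$
For bounded $f$, we have
$$\pa_X(j_n*f)(x)-j_n*\dv(fX)(x)=\int\na j_n(x-y)\cdot\bigl(X(x)-X(y)\bigr)f(y)\,dy.$$
Hence $\|\pa_X(j_n*f)\|_p\les\|\pa_Xf\|_p+\|\na X\|_p\|f\|_\infty$. Also, $\na[\chi(\cdot/n)]$ is bounded in $L^p$, because $p>3$. The approximate data thus satisfy \eqref{hyp:rho} and \eqref{hyp:eps} with the same family $\cX_0$, and with $A$ and $\eps$ replaced by $C$ and $C\eps$. After decreasing $\eps_0$, Proposition~\ref{p:apriori} provides global regular solutions with uniform bounds.

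The data $\omega(\rho_0^n,u_0^n,q_0^n)$ converge in $L^2$, and $\omega\rho^n_0$ converges in $L^3$. By Lemma~\ref{l:stab} and \eqref{extra}, for every $T$, the sequence $(\tilde u^n,H^n,\tilde q^n)$ converges in $C([0,T];L^2_{loc})$, and $\na\tilde u^n$ converges in $L^2_T(L^2_{loc})$. Since $H^n$, $(H^n)^{-1}$ and $\tilde q^n$ are uniformly bounded, we may pass to the limit in \eqref{LS}.

The flows converge locally uniformly to $\psi(t,y)=y+\int_0^t\tilde u(s,y)\,ds$. This map is bi-Lipschitz, since $\|H-\Id\|_\infty\leq C\eps<1/2$. Going back to Eulerian coordinates, we obtain a solution of \eqref{NS}. The bounds of Proposition~\ref{p:apriori} pass to the limit by weak lower semicontinuity and Fatou's lemma. For \eqref{est:tang}, note that the fields $X_0$ are fixed, so that $\pa_{X_0}\psi^n$ and $\pa_{X_0}\tilde\rho^n$ converge as distributions. In particular, the solution is a Lipschitz solution, and Theorem~\ref{t:global} is proved.

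By \eqref{cauchy}, $\psi(t)-\Id$ converges in $W^{1,\infty}$ as $t\to\infty$, and \eqref{est:psi} holds. The two bounds for the density follow from $\tilde\rho=\rho_0/J$, and \eqref{est:tang} extends to $t=\infty$ by lower semicontinuity. Finally, $\psi(t)^{-1}\to\psi_\infty^{-1}$ uniformly, with Jacobians bounded above and below. Approximating $\rho_\infty\circ\psi_\infty$ in $L^s_{loc}$ by continuous functions, we get $\rho(t)\to\rho_\infty$ in $L^s_{loc}$.\qed

\subsection{Proof of Corollary~\ref{c:contact}}

Write $\Omega=\{f>0\}$, where $f$ is smooth, $\pa\Omega=\{f=0\}$ and $\na f\neq0$ on $\pa\Omega$. We may take $f$ constant outside a ball if $\Omega$ is bounded, and affine outside a ball otherwise. For small $c>0$, choose a smooth function $\chi$ which vanishes near $\pa\Omega$, equals $1$ on $\{|\na f|\leq c\}$, and has compactly supported gradient.

The six fields $e_i\times\na f$ and $\chi e_i$ form a non-degenerate family $\cX_0$. They are tangent to $\pa\Omega$, so $\pa_{\cX_0}\rho_0=0$. With $p=6$, we have $\eps\les\eps'$, and both theorems apply.

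The fields $e_i\times\na f$ span the tangent planes of $\pa\Omega$. By \eqref{est:tang} and Morrey's inequality, the approximate flows are within $C\eps'$ of the identity in $C^{1,1/2}(\pa\Omega)$. This bound is preserved as $n\to\infty$ and as $t\to\infty$. The assertion on the density follows from $\tilde\rho=\rho_0/J$.\qed

\section{Norm inflation without tangential regularity}\label{s:inflation}

This section is devoted to the proof of Theorem~\ref{t:inflation}. We follow the strategy of T. Elgindi and N. Masmoudi \cite{EM}: the solution is controlled in an algebra that is stable under singular integrals, for data on which those singular integrals are large.

\subsection{The data}

Let $\chi\in C_c^\infty(B(0,1))$ equal $1$ on $B(0,1/2)$, and let $\varphi(x):=x_1x_2\chi(x)$. Then $\Delta\varphi$ is supported in $\{1/2\leq|x|<1\}$. For $R\geq1$ and an integer $n\geq1$, set
$$\Psi(x):=\frac Rn\sum_{j=0}^{n-1}4^{-j}\varphi(2^jx),\qquad u_0:=\na\Psi,\qquad q_0:=\nu\Delta\Psi.$$
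Then $\dv\S(\na u_0)=\na q_0$. The terms of the sum defining $q_0$ have disjoint supports, and $\Psi$ is supported in the unit ball. Hence
\begin{equation}\label{smalldata}
\|u_0\|_{L^1\cap H^1}+\|q_0\|_{L^1\cap L^\infty}\les R/n.
\end{equation}
We take $n$ so large that $|q_0|\leq\bar P/2$. At the origin,
\begin{equation}\label{origin}
q_0(0)=0\qquad\hbox{and}\qquad\na u_0(0)=R\,(e_1\otimes e_2+e_2\otimes e_1).
\end{equation}
Finally, by dilation invariance, the Fourier transforms of $\na u_0$ and $q_0$ have $L^1$ norm $O(R)$. In the rest of this section, constants are independent of $R$ and $n$.

\subsection{Bounds in the Wiener algebra}

Consider the maximal regular solution in Lagrangian coordinates, and set $W:=\na\tilde u$. For $T<T^*$, let
$$\wn f:=(2\pi)^{-3}\int_{\R^3}\sup_{0\leq t\leq T}|\widehat f(t,\xi)|\,d\xi.$$
This is an algebra norm, and it dominates the supremum norm. We study
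$$y(T):=\wn{W-\na u_0}+\wn{\tilde q-q_0}.$$

For a regular solution, $W\in L^2_T(H^3)$, $\pa_tW\in L^2_T(H^1)$ and $\pa_t\tilde q\in L^2_T(H^2)$. It follows that $(1+|\xi|^2)\sup_t|(\widehat W,\widehat{\tilde q})|$ belongs to $L^2_\xi$. So $y$ is finite and, by dominated convergence, continuous. Also $y(0)=0$.

Assume that $y(T)\leq R$ and $TR\leq c$, with $c$ small. Then $\wn W+\wn{\tilde q}\les R$ and $\wn{H-\Id}\les TR$. By Neumann series, also $\wn{H^{-1}-\Id}+\wn{J-1}\les TR$. The last equation of \eqref{LS} is
\begin{equation}\label{qideal}
\pa_t\tilde q=-\gamma(\bar P+\tilde q)\tr(WH^{-1})+(\gamma-1)\,\S(WH^{-1}):(WH^{-1}),
\end{equation}
so $\wn{\tilde q-q_0}\les TR^2$.

The function $V:=\tilde u-u_0$ vanishes at $t=0$ and solves $\bar\rho\,\pa_tV+\cL V=\dv\mathcal G$, where
$$\mathcal G:=\bigl(J\S(WH^{-1})H^{-T}-\S(W)\bigr)-\tilde q\,(JH^{-T}-\Id)-(\tilde q-q_0)\,\Id.$$
We have $\wn{\mathcal G}\les TR^2$. By Duhamel's formula,
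$$|\xi|\,|\widehat V(t,\xi)|\les\int_0^t|\xi|^2e^{-\mu(t-s)|\xi|^2/\bar\rho}\,|\widehat{\mathcal G}(s,\xi)|\,ds\les\sup_{0\leq s\leq T}|\widehat{\mathcal G}(s,\xi)|.$$
Hence $y(T)\leq CTR^2$, which is at most $R/2$ if $c$ is small. By continuity, this bound holds for all $T<T^*$ such that $TR\leq c$.

On such an interval, $\|\na u\|_\infty\les R$, the density is close to $\bar\rho$, and $P\les R$. Moreover $h\geq0$, because $2\mu+3\lambda\geq0$. Thus $\dot P\geq-\gamma P\dv u$, and $P$ stays bounded away from zero. Proposition~\ref{p:local} now shows that $T^*>c/R$.

\subsection{Growth of the pressure}

For $t\leq T\leq c/R$, we have $|WH^{-1}-\na u_0|\les TR^2$. By \eqref{origin}, $\dv u_0(0)=0$ and $\S(\na u_0):\na u_0=4\mu R^2$ at the origin. So \eqref{qideal} gives
$$\pa_t\tilde q(t,0)=4(\gamma-1)\mu R^2+O(TR^3).$$
Take $T=c'/R$, with $c'\leq c$ small enough. Then $\tilde q(T,0)\geq2(\gamma-1)\mu c'R$.

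Choose $R$ so large that $T\leq\delta$ and $\tilde q(T,0)\geq1/\delta$. Then choose $n$ so large that the left-hand side of \eqref{smalldata} is at most $\delta$. Theorem~\ref{t:inflation} is proved.\qed

\appendix
\section{Proof of the continuation criterion}

We prove part (ii) of Proposition~\ref{p:local}. Assume that $T^*<\infty$. All bounds below are on $[0,T^*[$, and constants may depend on the solution. Let $L:=1+\|\na u\|_\infty$, which is in $L^2(0,T^*)$.

Identities \eqref{E0}, \eqref{E1} and \eqref{E2} require no smallness. We apply them to $(u,q)$, for which $|g|\les L^2$ and $|\dot q|\les L|\na u|$. By Gronwall's lemma, \eqref{E0} bounds $(u,q)$ in $L^\infty(L^2)$. Then \eqref{E1} bounds $\na u$ in $L^\infty(L^2)$, and \eqref{E2} bounds $\dot u$ in $L^\infty(L^2)\cap L^2(H^1)$. By \eqref{ell6}, $\na u$ is bounded in $L^\infty(L^6)$, so $u$ is bounded.

Let $z:=(\rho-\bar\rho,q)$. Then $\dot z$ is the sum of a linear and a quadratic function of $\na u$, with coefficients that are smooth in $z$. By \eqref{ell}, $\|\na^2u\|_6\les\|\dot u\|_6+\|\na z\|_6$. Hence
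$$\frac d{dt}\|\na z\|_6\les L^2\|\na z\|_6+L\|\na^2u\|_6\les L^2\|\na z\|_6+L\|\dot u\|_6.$$
So $\na z\in L^\infty(L^6)$, and $L_1:=L+\|\na^2u\|_6$ belongs to $L^2(0,T^*)$.

For $|\alpha|\leq3$, Leibniz' formula gives
$$\|[\pa^\alpha,u\cdot\na]z\|_2\les L_1\|z\|_{H^3}+\|\na z\|_6\|\na u\|_{W^{2,3}}.$$
By Moser's product and composition estimates, $\|\dot z\|_{H^3}\les L^2\|z\|_{H^3}+L\|\na u\|_{H^3}$. Therefore
$$\frac d{dt}\|z\|_{H^3}^2\les L_1^2\|z\|_{H^3}^2+L\|\na u\|_{H^3}\|z\|_{H^3}.$$

Next, for $|\alpha|\leq2$, apply $\pa^\alpha$ to $\pa_tu+\rho^{-1}\cL u=-\rho^{-1}\na q-u\cdot\na u$, and test with $\cL\pa^\alpha u$. The right-hand side is at most $C\|(z,u)\|_{H^3}$ in $H^2$. The commutator satisfies
$$\|[\pa^\alpha,\rho^{-1}]\cL u\|_2\les\|\na z\|_6\|\na^2u\|_{W^{1,3}}+\|z\|_{H^3}\|\na^2u\|_6\les\|u\|_{H^3}^{1/2}\|\na^2u\|_{H^2}^{1/2}+L_1\|z\|_{H^3}.$$
Thus
$$\frac d{dt}\sum_{|\alpha|\leq2}a(\pa^\alpha u)+c\|\na^2u\|_{H^2}^2\les L_1^2\|(z,u)\|_{H^3}^2.$$
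We add the last inequality for $z$, use Young's inequality, and recall that $u$ is bounded in $L^2$. Gronwall's lemma then bounds $(z,u)$ in $H^3$. By part (i), the solution extends beyond $T^*$, a contradiction.\qed

\end{document}
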